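\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ave}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[Curves with comparable harmonic measures]{Rectifiability of curves with comparable harmonic measures and the sharp constant $e^{2\pi}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Jordan curves whose inner and outer harmonic measures are comparable, that is, whose conformal welding is bi-Lipschitz. Let $K$ be the ratio of the upper and lower bounds of the density. G. David showed that the curve is chord-arc when $K$ is close to $1$, while S. Semmes and C. Bishop constructed non-rectifiable examples. We prove that the transition takes place exactly at $K=e^{2\pi}$. For every $K$ we also find the critical Hardy exponent of the derivative of the Riemann map, which is $1/2+2\pi^2/(\log K)^2$. This gives the exact range of $L^q$ solvability of the Dirichlet problem for a family of elliptic equations with complex $t$-independent coefficients.
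\end{abstract}

\maketitle

\section{Introduction}
Let $\Gamma\subset\C$ be a Jordan curve surrounding the origin. Let $\omega$ be the harmonic measure of the inner domain with pole at $0$, and $\omega^*$ that of the outer domain with pole at $\infty$. We ask how regular $\Gamma$ has to be if
\begin{equation}\label{eq:comp}
c\,\omega\le\omega^*\le cK\,\omega\qquad\text{for some } c>0.
\end{equation}
Let $f$ and $g$ map the inside and the outside of the unit circle $\T$ conformally onto these domains, with $f(0)=0$ and $g(\infty)=\infty$. Then \eqref{eq:comp} says that the welding $g^{-1}\circ f\colon\T\to\T$ is bi-Lipschitz, and that the modulus of its derivative varies at most by the factor $K$. Recall that $\Gamma$ is \emph{chord-arc} if any two of its points $w,w'$ are joined by a subarc of length at most $C|w-w'|$.

Our main result answers the question for each value of $K$.

\begin{thm}\label{thm:main}
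Let $K>1$ and
\[
p_K:=\frac12+\frac{2\pi^2}{(\log K)^2}.
\]
Consider the curves satisfying \eqref{eq:comp}.
\begin{itemize}
\item[(1)] All of them have $f'\in H^p$ for every $p<p_K$. Some have $f'\notin H^{p_K}$.
\item[(2)] If $K<e^{2\pi}$, all of them are chord-arc, with a constant depending only on $K$. Moreover,
\begin{equation}\label{eq:length}
\frac1{2\pi}\int_\Gamma\frac{|dw|}{|w|}\le\frac{1}{\cos(\frac14\log K)},
\end{equation}
and this bound is the best possible.
\item[(3)] If $K=e^{2\pi}$, all of them have Hausdorff dimension $1$, but some are not rectifiable.
\item[(4)] If $K>e^{2\pi}$, some have Hausdorff dimension greater than $1$.
\end{itemize}
\end{thm}

\begin{rem}
The obvious candidate for an extremal curve is a logarithmic spiral, at whose centre $d\omega^*/d\omega$ jumps by the factor $K$. There $f$ behaves like $z^\lambda$ with $\lambda=(1+\frac{i}{2\pi}\log K)^{-1}$, and the critical exponent is $2p_K$. The true exponent is half of this, and our examples oscillate on infinitely many scales.
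\end{rem}

Theorem \ref{thm:main} has a counterpart for elliptic equations in the half-plane $\{(x,t):t>0\}$. For a measurable $a\colon\R\to[K^{-1/2},K^{1/2}]$ let
\begin{equation}\label{eq:A}
A(x)=\frac1{1+a(x)}\begin{pmatrix}2&i(1-a(x))\\ i(1-a(x))&2a(x)\end{pmatrix}.
\end{equation}
This matrix is bounded and uniformly accretive. Given $\varphi\in C_c^\infty(\R)$, let $u_\varphi$ be the unique solution of $\operatorname{div}A\nabla u=0$ with $\nabla u\in L^2$ and trace $\varphi$. Put $N_*u(x_0)=\sup_{|x-x_0|<t}|u(x,t)|$. We say that $(D_q)$ holds if $\|N_*u_\varphi\|_{L^q}\le C\|\varphi\|_{L^q}$ for all such $\varphi$.

\begin{thm}\label{thm:pde}
Let $K>1$ and $1<q<\infty$. Then $(D_q)$ holds for all the matrices \eqref{eq:A} if and only if $q/(q-1)<p_K$.
\end{thm}

For example, $(D_2)$ holds for the whole family exactly when $\log K<2\pi/\sqrt3$.

The closest earlier results are those of David, Semmes and Bishop. David \cite{Da} proved that a welding $h$ produces a chord-arc curve if $\log h'$ has small BMO norm. This covers $K$ sufficiently close to $1$. Semmes \cite{Se} showed that a bi-Lipschitz welding can produce a non-rectifiable curve, and Bishop \cite{Bi} showed that the dimension can exceed $1$. To our knowledge, the value of $K$ separating these two behaviours was not known, and the critical Hardy exponent was not known for any $K>1$.

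The qualitative theory is well developed. The relation between the two harmonic measures and the tangent points of $\Gamma$ is described in \cite{BCGJ}. The quasicircles whose harmonic measures are $A_\infty$-equivalent are those with $\log f'\in\mathrm{BMOA}$; see Astala--Zinsmeister \cite{AZ} and Bishop--Jones \cite{BJ}. For two-phase problems in higher dimensions, with a logarithmic density of vanishing mean oscillation, see Kenig--Toro \cite{KT}.

For real $t$-independent coefficients $(D_q)$ holds for some $q$. This is due to Kenig, Koch, Pipher and Toro \cite{KKPT} in the plane, and to Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP} in general. Barton \cite{Ba} extended the planar theory to coefficients with a sufficiently small imaginary part. Theorem \ref{thm:pde} concerns a special family, but within that family it is exact and not perturbative. Its proof writes a solution as a sum of two holomorphic functions of different variables, as is customary for constant coefficients (see e.g. \cite{BFM}).

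The upper bounds come from a functional which is monotone along the level curves of $f$. Monotonicity of a Bellman functional along a flow is a well-known principle; see Petermichl--Volberg \cite{PV}. Level curves were used by Viklund--Wang \cite{VW} to obtain monotonicity of the Loewner energy. The cosine in our functional plays the same role as in Zygmund's theorem on the conjugate of a bounded function \cite[Chapter VII]{Zy}. The new points are the functional itself and the two-point inequality which makes it monotone. Our examples insert oscillations on widely separated scales, in the spirit of \cite{Se}, \cite{Bi} and Wolff \cite{Wo}.

\subsection{Notation}
The constants implicit in $\lesssim$ and $\approx$ depend only on $K$ and the exponents, unless stated otherwise. We also use the following notation:
\begin{itemize}
\item $\HH_+$ and $\HH_-$ are the upper and lower half-planes;
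\item $3I$ is the interval concentric with $I$ and three times as long;
\item $\ave{v}_I$ is the mean of $v$ over $I$, and $\ave v=\ave v_{[0,2\pi]}$;
\item $\cA_K$ is the set of measurable functions $a\colon\R\to[K^{-1/2},K^{1/2}]$;
\item $\cP_K$ consists of the $2\pi$-periodic members of $\cA_K$;
\item $\nu=\sqrt{2p-1}$ whenever $p>1/2$ is given.
\end{itemize}
Both $\cA_K$ and $\cP_K$ carry the weak$^*$ topology, in which they are compact and metrisable. Note that $p\le p_K$ if and only if $\nu\log K\le2\pi$.

\section{Plan of the proof and first reductions}
We use the basic theory of quasiconformal maps as presented in \cite{AIM}: the existence and uniqueness theorem for the Beltrami equation, compactness of normalised families, removability of lines, and quasisymmetry. From \cite{Du} we use two facts about Hardy spaces. First, $f'\in H^1$ if and only if $\Gamma$ is rectifiable, and then $f|_\T$ is absolutely continuous with the natural derivative. Second, a function in $H^s$, $s>0$, with boundary values in $L^p$ belongs to $H^p$ (Smirnov's theorem).

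\subsection{Reduction to weldings of the line}\label{ss:line}
For $a\in\cA_K$ let $h_a(x)=\int_0^xa$ and $\tilde h_a(x+iy)=h_a(x)+iy$. Let $\Phi_a$ be the quasiconformal map of $\C$ which fixes $0$ and $2\pi$ and has the complex dilatation
\[
0\quad\text{in }\HH_+,\qquad \frac{a(x)-1}{a(x)+1}\quad\text{in }\HH_-.
\]
The second expression is the dilatation of $\tilde h_a$. Hence $F_a:=\Phi_a$ is conformal in $\HH_+$, the map $G_a:=\Phi_a\circ\tilde h_a^{-1}$ is conformal in $\HH_-$, and
\[
F_a=G_a\circ h_a\quad\text{on }\R.
\]
Conversely, suppose that $F$ and $G$ map $\HH_\pm$ conformally onto the two sides of a Jordan curve through $\infty$, fix $\infty$, and satisfy $F=G\circ h_a$. Then $F$ and $G\circ\tilde h_a$ glue to a quasiconformal map, so $F$ is a complex affine image of $F_a$. We also note that replacing $a(x)$ by $a(\lambda x+x_0)$, $\lambda>0$, replaces $\Phi_a(z)$ by a complex affine image of $\Phi_a(\lambda z+x_0)$.

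\begin{lem}\label{lem:cont}
If $a_k\to a$ in $\cA_K$, then $\Phi_{a_k}\to\Phi_a$ and $\Phi_{a_k}^{-1}\to\Phi_a^{-1}$ locally uniformly.
\end{lem}
\begin{proof}
The maps are normalised and $K^{1/2}$-quasiconformal, so it suffices to identify a subsequential limit $\Phi$. It is conformal in $\HH_+$. Since $h_{a_k}\to h_a$ locally uniformly, $\Phi\circ\tilde h_a^{-1}$ is conformal in $\HH_-$. Thus $\Phi=\Phi_a$.
\end{proof}

Let $a\in\cP_K$. Then $\Phi_a$ conjugates $z\mapsto z+2\pi$ to a complex affine map without fixed points, and so $\Phi_a(z+2\pi)=\Phi_a(z)+2\pi$. The formulas
\[
f(e^{iz})=e^{iF_a(z)},\qquad g(e^{iz/\ave a})=e^{iG_a(z)}
\]
define the two conformal maps of the Jordan curve $\Gamma_a:=\exp(iF_a(\R))$. At the point $f(e^{ix})$ we have $d\omega^*/d\omega=a(x)/\ave a$. Hence $\Gamma_a$ satisfies \eqref{eq:comp}.

Every curve satisfying \eqref{eq:comp} is a rotated and dilated copy of some $\Gamma_a$. Indeed, write $g^{-1}(f(e^{ix}))=e^{ih(x)}$ and put $a=h'/(cK^{1/2})$. After a real affine change of variable in the second map, the uniqueness statement above applies to $-i\log f(e^{iz})$ and $-i\log g(e^{iz})$.

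For $a\in\cP_K$ define
\[
M_p(a):=\sup_{y>0}\,\ave{|F_a'(\cdot+iy)|^p}.
\]
We have $F_a'(z)=\zeta f'(\zeta)/f(\zeta)$ with $\zeta=e^{iz}$. So the supremum is the limit as $y\to0$, it is at least $1$, and it is finite if and only if $f'\in H^p$. The left side of \eqref{eq:length} equals $M_1(a)$. By Lemma \ref{lem:cont}, $M_p$ is lower semicontinuous on $\cP_K$.

\subsection{Reduction to a weighted inequality}
All our upper bounds follow from the next statement.

\begin{prop}\label{prop:key}
Let $1/2<p\le p_K$, let $a\in\cP_K$ be real analytic, and put $\alpha=\ave a$. Then
\begin{equation}\label{eq:key}
\Big\langle|F_a'|^p\,a^{(1-p)/2}\cos\Big(\frac\nu2\log a\Big)\Big\rangle\le\alpha^{(1-p)/2}\cos\Big(\frac\nu2\log\alpha\Big).
\end{equation}
\end{prop}

For analytic $a$ the map $G_a\circ h_a$ continues $F_a$ conformally across $\R$. So the left side makes sense, and $M_p(a)=\ave{|F_a'|^p}$. Every member of $\cP_K$ is the limit of its Poisson means, which are analytic. Thus \eqref{eq:key} and lower semicontinuity give
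\begin{equation}\label{eq:global}
M_p(a)\le\frac{K^{|p-1|/2}}{\cos(\frac\nu4\log K)},\qquad a\in\cP_K,\quad \tfrac12<p<p_K.
\end{equation}
This contains \eqref{eq:length} and the first half of Theorem \ref{thm:main}(1).

\subsection{From the global estimate to local ones}
For $I=[x_1,x_2]$ put $d_a(I)=|F_a(x_2)-F_a(x_1)|$.

\begin{lem}\label{lem:local}
Suppose that $a,b\in\cA_K$ agree on $3I$. Then
\[
\frac{|\Phi_a(z)-\Phi_a(z')|}{d_a(I)}\approx\frac{|\Phi_b(z)-\Phi_b(z')|}{d_b(I)},\qquad z,z'\in I\times[-|I|,|I|].
\]
\end{lem}
\begin{proof}
By affine invariance we may take $I=[0,2\pi]$, so that $d_a(I)=d_b(I)$. Let $S$ be the open vertical strip over $3I$. The homeomorphism $\Psi=\Phi_a\circ\Phi_b^{-1}$ is conformal in $\Phi_b(S)$, because the two dilatations agree in $S$. Consider the divided difference of $\Psi$ at the points $\Phi_b(z)$ and $\Phi_b(z')$, understood as a derivative if $z=z'$. It does not vanish. By Lemma \ref{lem:cont} and Cauchy's formula it is continuous in $(a,b,z,z')$, and these parameters range over a compact set.
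\end{proof}

Let $a\in\cA_K$ and let $I$ be an interval. After rescaling we have $3I=[0,2\pi]$. Let $b$ be the periodic extension of $a|_{3I}$. Then $d_b(I)\approx1$, and Lemma \ref{lem:local} and \eqref{eq:global} yield
\[
\sup_{0<y<|I|}\ave{|F_a'(\cdot+iy)|^p}_I^{1/p}\lesssim\frac{d_a(I)}{|I|},\qquad \tfrac12<p<p_K.
\]
If $K<e^{2\pi}$, then $p_K>1$. Letting $y\to0$, we see that $F_a$ is locally absolutely continuous on $\R$ and that
\begin{equation}\label{eq:RH}
\ave{|F_a'|^p}_I^{1/p}\lesssim\frac{d_a(I)}{|I|},\qquad 1\le p<p_K.
\end{equation}
The case $p=1$ says that $F_a(\R)$ is chord-arc. For periodic $a$ this curve lies in a strip $|\operatorname{Im}w|\lesssim1$, where $e^{iw}$ is bi-Lipschitz with respect to the distance of $\C/2\pi\mathbb Z$. Given two points of $\Gamma_a$, we join lifts of them at minimal distance and project the arc. This shows that $\Gamma_a$ is chord-arc.

Proposition \ref{prop:key} is proved in Sections \ref{sec:two} and \ref{sec:flow}. The remaining claims of Theorem \ref{thm:main} are proved in Sections \ref{sec:sharp} and \ref{sec:dim}, and Theorem \ref{thm:pde} in Section \ref{sec:pde}.

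\section{The two-point inequality}\label{sec:two}
Fix $p>1/2$ and define
\begin{align*}
B(n,r)&=e^{pn+(p+1)r}\cos\nu r,\\
Q(n,r)&=\tfrac12e^{pn+(p-1)r}\big[(p-1)\cos\nu r+\nu\sin\nu r\big].
\end{align*}

\begin{lem}\label{lem:two}
Let $n_1,n_2\in\R$ and $|\nu r_1|,|\nu r_2|\le\pi/2$. Write $B_j=B(n_j,r_j)$ and $Q_j=Q(n_j,r_j)$. Then
\[
T:=p(B_1-B_2)(n_1-n_2)+(Q_1-Q_2)(e^{2r_1}-e^{2r_2})\ge0.
\]
\end{lem}
\begin{proof}
Put $s=r_1-r_2$ and $\theta=\nu s$. By continuity we may assume that $0<|\theta|<\pi$. For fixed $s$ and $n_1-n_2$, the quantity
\[
\widetilde T:=e^{-pn_2-(p+1)r_2}\,T
\]
is a linear combination of $\cos\nu r_1$ and $\sin\nu r_1$. The admissible values of $\nu r_1$ form an interval of length $\pi-|\theta|<\pi$. Such a combination is non-negative on the interval if it is non-negative at both ends. At an end, one of the numbers $\nu r_j$ equals $\pm\pi/2$. As $T$ is symmetric in the two points, we may assume that $\nu r_1=\epsilon\pi/2$, where necessarily $\epsilon=\operatorname{sgn}s$.

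Now $\cos\nu r_2=\epsilon\sin\theta>0$ and $\sin\nu r_2=\epsilon\cos\theta$. Set
\[
y=p(n_1-n_2)+(p-1)s,\qquad m=\frac{e^{2s}-1}{2s}>0.
\]
Substitution gives
\[
\frac{\widetilde T}{\epsilon\sin\theta}=\frac{m\theta}{\sin\theta}\,e^y-y-(p-1)s(m-1)-m\theta\cot\theta.
\]
We use the inequality $ce^y-y\ge1+\log c$, $c>0$, and the identity $p-1=(\nu^2-1)/2$. They show that the right side is at least $T_1+T_2$, where
\begin{align*}
T_1&=\log m+1-m+\frac s2(m-1),\\
T_2&=\log\frac\theta{\sin\theta}+m(1-\theta\cot\theta)-\theta^2\,\frac{m-1}{2s}.
\end{align*}

The term $T_1$ depends only on $s$ and tends to $0$ as $s\to0$. With $\mu=(m-1)/s$ we have $dm/ds=2m-\mu$, and therefore
\[
\frac{dT_1}{ds}=(2m-\mu)\frac{1-m}{m}+sm=\frac sm\,(m-\mu)^2.
\]
This has the sign of $s$, so $T_1\ge0$.

For $|\theta|<\pi$ the Taylor series of $\log(\theta/\sin\theta)$ and $1-\theta\cot\theta$ converge and have non-negative coefficients. Their first terms are $\theta^2/6$ and $\theta^2/3$. Also, $m=\int_0^1e^{2s\tau}\,d\tau$ and $(m-1)/(2s)=\int_0^1(1-\tau)e^{2s\tau}\,d\tau$. Hence
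\[
\frac{T_2}{\theta^2}\ge\frac16+\int_0^1\Big(\tau-\frac23\Big)e^{2s\tau}\,d\tau=\frac{2s^2}3\int_0^1\tau(1-\tau)^2e^{2s\tau}\,d\tau\ge0.
\]
The equality follows by integrating the last integral by parts twice.
\end{proof}

\section{The flow along the level curves}\label{sec:flow}
Let $a$ and $\alpha$ be as in Proposition \ref{prop:key}, and write $F=F_a$. For $t\ge0$ let $g_t$ map the outside of $\T$ conformally onto the outside of $f(e^{-t}\T)$, with $g_t(\infty)=\infty$ and $g_t'(\infty)>0$. Put $G_t(z)=-i\log g_t(e^{iz/\alpha})$, with a branch continuous in $t$. Define $h_t$ and $a_t$ by
\begin{equation}\label{eq:weld}
G_t(h_t(x))=F(x+it),\qquad a_t=h_t'.
\end{equation}
Each $a_t$ is positive and $2\pi$-periodic, and $a_0=a$.

The curves $\varrho^{-1}f(\varrho\T)$ extend to a smooth family of smooth Jordan curves for $0\le\varrho\le1$. At $\varrho=0$ the curve is a circle centred at the origin. By Schauder theory the outer Green functions, and hence the normalised outer conformal maps, depend smoothly on $\varrho$ up to the boundary. Thus everything in \eqref{eq:weld} is smooth in $(x,t)$. Moreover, uniformly in $x$,
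\begin{equation}\label{eq:limit}
F'(x+it)\to1\quad\text{and}\quad a_t(x)\to\alpha\qquad\text{as }t\to\infty.
\end{equation}

\subsection{The evolution equations}
Let
\[
\Lambda v(\xi)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{v(\xi)-v(\eta)}{(\xi-\eta)^2}\,d\eta,
\]
so that $\Lambda e^{i\lambda\xi}=|\lambda|e^{i\lambda\xi}$. For a smooth $2\pi$-periodic $v$ put
\[
\Lambda_tv=a_t\cdot[\Lambda(v\circ h_t^{-1})]\circ h_t.
\]
A change of variables and symmetrisation give
\begin{equation}\label{eq:form}
\ave{w\,\Lambda_tv}=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_\R(w(x)-w(y))(v(x)-v(y))\,\frac{a_t(x)a_t(y)\,dy\,dx}{(h_t(x)-h_t(y))^2}
\end{equation}
for smooth $2\pi$-periodic $v$ and $w$. We will only need that the kernel is positive.

Write $\log F'(x+it)=\ell+i\beta$ and $n=\ell-\log a_t$.

\begin{lem}\label{lem:evol}
We have
\[
\partial_ta_t=-\Lambda_ta_t\qquad\text{and}\qquad\partial_t\ell=\Lambda_tn.
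\]
Moreover, $a_t\in\cP_K$ for all $t\ge0$.
\end{lem}
\begin{proof}
Suppose that $U+iV$ is bounded, periodic and holomorphic in $\HH_-$, and smooth up to $\R$. Its boundary function has no positive frequencies, and so
\begin{equation}\label{eq:CR}
U'=\Lambda V,\qquad V'=-\Lambda U\qquad\text{on }\R.
\end{equation}
This applies to $\partial_tG_t/G_t'$ and to $\log G_t'$.

Differentiating \eqref{eq:weld} in $x$ and in $t$, we obtain
\[
(\log G_t')\circ h_t=n+i\beta,\qquad \frac{\partial_tG_t}{G_t'}\circ h_t=-\partial_th_t+ia_t.
\]
The second identity and \eqref{eq:CR} give $-\partial_x\partial_th_t=\Lambda_ta_t$. The first identity and \eqref{eq:CR} give $\partial_x\beta=-\Lambda_tn$, and $\partial_t\ell=-\partial_x\beta$ by the Cauchy--Riemann equations. This proves both equations.

Let $\Theta\ge0$ be a smooth convex function whose zero set is $[K^{-1/2},K^{1/2}]$. By \eqref{eq:form},
\[
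\frac d{dt}\ave{\Theta(a_t)}=-\ave{\Theta'(a_t)\Lambda_ta_t}\le0.
\]
Since $\ave{\Theta(a_0)}=0$, it follows that $a_t\in\cP_K$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
Consider
\[
J(t)=\Big\langle e^{p\ell}\,a_t^{(1-p)/2}\cos\Big(\frac\nu2\log a_t\Big)\Big\rangle.
\]
With $r=\frac12\log a_t$ the integrand equals $B(n,r)$. As a function of $\ell$ and $a_t$, it has the partial derivatives $pB(n,r)$ and $-Q(n,r)$. Lemma \ref{lem:evol} therefore gives
\[
J'(t)=p\,\ave{B(n,r)\,\Lambda_tn}+\ave{Q(n,r)\,\Lambda_t(e^{2r})}.
\]
By \eqref{eq:form}, this is the integral against a positive kernel of the expression $T$ of Lemma \ref{lem:two}, formed from the values of $(n,r)$ at $x$ and at $y$. That lemma applies, because $a_t\in\cP_K$ implies
\[
|\nu r|\le\frac\nu4\log K\le\frac\pi2.
\]
So $J$ is non-decreasing. The left side of \eqref{eq:key} is $J(0)$, and by \eqref{eq:limit} the right side is $\lim_{t\to\infty}J(t)$. \qed

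\section{The critical exponent}\label{sec:sharp}
Fix $p\in(1/2,p_K]$. For $\alpha\in[K^{-1/2},K^{1/2}]$ define
\[
\cB(\alpha):=\sup\{M_p(b):\ b\in\cP_K,\ \ave b=\alpha\}\in[1,\infty].
\]
We bound $\cB$ from below by inserting rescaled weldings into one another.

\subsection{Inserting a welding on a small scale}
If $a$ is equal to a constant $\alpha$ on an interval, then $F_a$ extends conformally across the interior of that interval. Indeed, $\Phi_\alpha$ is the identity on $\overline{\HH_+}$, and the extension is $\Phi_a\circ\Phi_\alpha^{-1}$.

\begin{lem}\label{lem:graft}
Let $a\in\cP_K$ take the constant values $\alpha_j$ on the intervals $I_j$ of a finite partition of $[0,2\pi)$. Let $b_j\in\cP_K$ satisfy $\ave{b_j}=\alpha_j$. For $k=1,2,\dots$ define $a_k\in\cP_K$ by $a_k(x)=b_j(kx)$, $x\in I_j$. Then $a_k\to a$ and
\[
\liminf_{k\to\infty}M_p(a_k)\ge\frac1{2\pi}\sum_jM_p(b_j)\int_{I_j}|F_a'|^p\,dx.
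\]
\end{lem}
\begin{proof}
We have $b_j(k\,\cdot)\to\alpha_j$, and so $a_k\to a$. Fix $j$ and a compact interval $I_j'$ in the interior of $I_j$. Note that $\Phi_{b_j(k\cdot)}(z)=\Phi_{b_j}(kz)/k$. By Lemma \ref{lem:cont},
\[
\Psi_k:=\Phi_{a_k}\circ\Phi_{b_j(k\cdot)}^{-1}\to\Phi_a\circ\Phi_{\alpha_j}^{-1}
\]
locally uniformly. For large $k$ these maps are conformal in a fixed neighbourhood of $I_j'$, so their derivatives converge there as well. Hence, for a fixed $y>0$ and uniformly in $x\in I_j'$,
\begin{align*}
F_{a_k}'(x+iy/k)&=\Psi_k'\big(F_{b_j}(kx+iy)/k\big)\,F_{b_j}'(kx+iy)\\
&=(F_a'(x)+o(1))\,F_{b_j}'(kx+iy).
\end{align*}
The last factor is periodic and oscillates rapidly. Thus
\[
\liminf_{k\to\infty}M_p(a_k)\ge\frac1{2\pi}\sum_j\ave{|F_{b_j}'(\cdot+iy)|^p}\int_{I_j'}|F_a'|^p\,dx.
\]
Now let $y\to0$ and let $I_j'$ exhaust the interior of $I_j$.
\end{proof}

\begin{lem}\label{lem:super}
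Suppose that $\phi$ is positive and continuous on $[K^{-1/2},K^{1/2}]$, and that $\phi\le\cB$. Then every real analytic $a\in\cP_K$ satisfies
\[
\cB(\ave a)\ge\ave{|F_a'|^p\phi(a)}.
\]
\end{lem}
\begin{proof}
Divide $[0,2\pi)$ into $N$ equal intervals, and let $a^N$ be obtained by averaging $a$ over each of them. Apply Lemma \ref{lem:graft} to $a^N$, with $k$ running through the multiples of $N$ so that the mean is preserved. Taking the supremum over the $b_j$, we get
\[
\cB(\ave a)\ge\ave{|F_{a^N}'|^p\phi(a^N)}\ge(1-o(1))\,\ave{|F_{a^N}'|^p\phi(a)},\qquad N\to\infty.
\]
Let $W$ be a bounded periodic outer function in $\HH_+$ with $|W|^p=\phi(a)$ on $\R$. As a function of $e^{iz}$, the product $F_{a^N}'W$ belongs to $H^{1/2}$ by \eqref{eq:global}. So Smirnov's theorem gives
\[
\ave{|F_{a^N}'|^p\phi(a)}\ge\ave{|(F_{a^N}'W)(\cdot+iy)|^p},\qquad y>0.
\]
Let $N\to\infty$, using Lemma \ref{lem:cont}, and then let $y\to0$.
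\end{proof}

\subsection{The lower bound}
The only curves we need to test with are circles not centred at the origin. Let $f(\zeta)=\zeta/(1-\delta\zeta)$, where $\delta>0$ is small. Then $\Gamma$ is a circle, and $\omega^*$ is its normalised arc length. So $d\omega^*/d\omega$ is proportional to $|f'|$, and it equals
\[
P_\delta(x)=\frac{1-\delta^2}{|1-\delta e^{ix}|^2}.
\]
Since $\zeta f'(\zeta)/f(\zeta)=(1-\delta\zeta)^{-1}$, Section \ref{ss:line} shows that
\begin{equation}\label{eq:circle}
|F_a'|^2=\frac{P_\delta}{1-\delta^2}\quad\text{on }\R,\qquad\text{whenever } a=\alpha P_\delta\in\cP_K.
\end{equation}

\begin{prop}\label{prop:lower}
If $0<\kappa<\nu$, then
\[
\cB(\alpha)\ge K^{-|p-1|/4}\,\alpha^{(1-p)/2}\,\frac{\cos(\frac\kappa2\log\alpha)}{\cos(\frac\kappa4\log K)}.
\]
\end{prop}
\begin{proof}
Let $\psi(\alpha)$ be the right side multiplied by an arbitrary constant in $(0,1)$. It suffices to prove that $\lambda:=\inf\cB/\psi\ge1$. The function $\psi$ is positive on $[K^{-1/2},K^{1/2}]$ and is less than $1$ at both endpoints. So $E:=\{\psi\ge1\}$ is a compact subset of the open interval. We have $0<\lambda<\infty$, since $\cB\ge1$ with equality at the endpoints. Outside $E$ we have $\cB/\psi\ge1$.

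The function $\chi(\alpha)=\alpha^{p/2}\psi(\alpha)$ is a multiple of $\operatorname{Re}\alpha^{(1+i\kappa)/2}$. Therefore
\[
\alpha^2\chi''=-\frac{1+\kappa^2}4\,\chi.
\]
We also have $\ave{P_\delta}=1$, $\ave{(P_\delta-1)^2}=2\delta^2+O(\delta^4)$ and $P_\delta-1=O(\delta)$. If $\delta$ is small, then $\alpha P_\delta\in\cP_K$ for every $\alpha\in E$. Apply Lemma \ref{lem:super} with $\phi=\lambda\psi$, and use \eqref{eq:circle} and Taylor's formula. Uniformly in $\alpha\in E$, this gives
\begin{align*}
\cB(\alpha)&\ge\lambda(1-\delta^2)^{-p/2}\alpha^{-p/2}\ave{\chi(\alpha P_\delta)}\\
&=\lambda\psi(\alpha)\Big[1+\frac{\nu^2-\kappa^2}4\,\delta^2+O(\delta^3)\Big].
\end{align*}
Fixing a small $\delta$, we obtain $\lambda\ge\min(1,(1+c)\lambda)$ for some $c>0$. Hence $\lambda\ge1$.
\end{proof}

If $K<e^{2\pi}$, take $p=\alpha=1$ and let $\kappa\to1$. This shows that \eqref{eq:length} is the best possible bound, and completes the proof of Theorem \ref{thm:main}(2).

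\subsection{The case $p=p_K$}
Now $\nu\log K=2\pi$. Letting $\kappa\to\nu$ in Proposition \ref{prop:lower}, we find that $\cB=\infty$ on the open interval $(K^{-1/2},K^{1/2})$.

For every $C$ the set $\{a\in\cP_K:M_p(a)\le C\}$ is closed. The step functions with values in the open interval are dense in $\cP_K$. By Lemma \ref{lem:graft}, each of them is a limit of functions with $M_p>C$. So these closed sets have empty interior, and Baire's theorem shows that
\begin{equation}\label{eq:generic}
M_{p_K}(a)=\infty\qquad\text{for a residual set of }a\in\cP_K.
\end{equation}
This completes the proof of Theorem \ref{thm:main}(1). For $K=e^{2\pi}$ we have $p_K=1$, so it also gives the non-rectifiable curves in (3).

\section{The case $K\ge e^{2\pi}$}\label{sec:dim}
\subsection{Dimension one at the threshold}
Let $a\in\cP_{e^{2\pi}}$ and $0<\varepsilon<1$. Put $b=a^{1-\varepsilon}$. By \eqref{eq:RH} the curve $F_b(\R)$ is locally rectifiable. The map $\Phi_a\circ\Phi_b^{-1}$ is $e^{\pi\varepsilon}$-quasiconformal, and hence locally H\"older continuous with exponent $e^{-\pi\varepsilon}$. So the dimension of $F_a(\R)$ is at most $e^{\pi\varepsilon}$. Letting $\varepsilon\to0$ finishes the proof of Theorem \ref{thm:main}(3).

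\subsection{Dimension greater than one above the threshold}
Let $K>e^{2\pi}$. By \eqref{eq:generic} there is $b\in\cP_{e^{2\pi}}$ such that $F_b([0,2\pi])$ has infinite length. Fix $\sigma\in(0,1)$ so small that
\[
\frac{\alpha-\sigma\ave b}{1-\sigma}\in[K^{-1/2},K^{1/2}]\qquad\text{for all }\alpha\in[e^{-\pi},e^\pi].
\]
Divide $[0,2\pi)$ into $N$ equal intervals $I_j$. Let $J_j$ be concentric with $I_j$ and of length $\sigma|I_j|$. Let $\lambda_j$ be the increasing affine map of $[-2\pi,4\pi]$ onto $J_j$.

For $a\in\cP_K$ with $\ave a=\ave b$, define a new periodic function by
\[
a\circ\lambda_j^{-1}\quad\text{on }J_j,\qquad\frac{\ave b_{I_j}-\sigma\ave b}{1-\sigma}\quad\text{on }I_j\setminus J_j.
\]
It belongs to $\cP_K$ and has the same mean as $b$ on every $I_j$. This operation contracts distances in $L^1(0,2\pi)$ by the factor $\sigma$, so it has a fixed point $a_N$. We have $a_N\to b$ as $N\to\infty$. By Lemma \ref{lem:cont} and the lower semicontinuity of length,
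\begin{equation}\label{eq:polygon}
\sum_jd_{a_N}(I_j)\to\infty,\qquad\max_jd_{a_N}(I_j)\to0.
\end{equation}

Put $F=F_{a_N}$ and $\gamma=F([0,2\pi])$. The maps $S_j=F\circ\lambda_j\circ F^{-1}$ send $\gamma$ onto pairwise disjoint subarcs of $\gamma$. The functions $a_N\circ\lambda_j$ and $a_N$ agree on $[-2\pi,4\pi]$. So Lemma \ref{lem:local} and quasisymmetry give
\[
\frac{|S_j(w)-S_j(w')|}{|w-w'|}\approx d_{a_N}(\lambda_j([0,2\pi]))\approx d_{a_N}(I_j)
\]
for distinct $w,w'\in\gamma$. The constants depend on $K$ and $\sigma$, but not on $N$.

By \eqref{eq:polygon}, for large $N$ the $S_j$ are contractions, and $|S_j(w)-S_j(w')|\ge c_j|w-w'|$ with $0<c_j<1$ and $\sum_jc_j>1$. The attractor of contractions with disjoint images and such lower bounds has Hausdorff dimension at least $s$, where $\sum_jc_j^s=1$; see \cite[Proposition 9.7]{Fa}. Here $s>1$, and the attractor lies in $\gamma$. Thus $\Gamma_{a_N}$ has dimension greater than $1$. The proof of Theorem \ref{thm:main} is complete.

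\section{The Dirichlet problem}\label{sec:pde}
Let $a\in\cA_K$, and write $\Phi=\Phi_a$ and $F=F_a$. To a point $(x,t)$ with $t>0$ we attach the points $w_\pm=\Phi(x\pm it)$.

\begin{lem}\label{lem:poisson}
For $\varphi\in C_c^\infty(\R)$ we have
\[
u_\varphi(x,t)=-\frac1{2\pi i}\int_\R\varphi'(y)\log\frac{F(y)-w_+}{F(y)-w_-}\,dy,
\]
with any branch of the logarithm that is continuous in $y$.
\end{lem}
\begin{proof}
Extend $\varphi$ to $\eta\in C_c^\infty(\C)$, and put $\tilde\eta=\eta\circ\Phi^{-1}$. This function has compact support, and it lies in $W^{1,s}$ for some $s>2$ by the higher integrability of quasiconformal maps. Define
\[
U_\pm(w)=\frac1\pi\iint_{\Phi(\HH_\mp)}\frac{\bar\partial\tilde\eta(\zeta)}{w-\zeta}\,d^2\zeta,
\]
where $d^2\zeta$ is the area measure. These functions are continuous in $\C$, their gradients are in $L^2$, and $U_\pm$ is holomorphic in $\Phi(\HH_\pm)$. Since $\Phi(\R)$ has zero area, $U_++U_-=\tilde\eta$.

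Put $u_\pm(x,t)=U_\pm(w_\pm)$. These functions have finite energy, because quasiconformal maps preserve the Dirichlet integral up to a constant. Their sum has the trace $\varphi$. Moreover, $u_+$ is a holomorphic function of $x+it$, and $u_-$ is a holomorphic function of $h_a(x)-it$. So $\nabla u_+$ is parallel to $(1,i)$ and $\nabla u_-$ to $(a,-i)$. The matrix $A$ sends these vectors to $(1,i)$ and $(1,-ia)$. Hence
\[
A\nabla u_\pm=\pm i\,(-\partial_tu_\pm,\partial_xu_\pm),
\]
which is divergence free. Therefore $u_\varphi=u_++u_-$.

Finally, the substitution $\zeta=\Phi(z)$ and Stokes' theorem give
\begin{align*}
U_\pm(w_\pm)&=-\frac1{2\pi i}\iint_{\HH_\mp}d\eta\wedge d\log(\Phi-w_\pm)\\
&=\mp\frac1{2\pi i}\int_\R\varphi'\log(F-w_\pm)\,dy.
\end{align*}
This is legitimate because $\log(\Phi-w_\pm)$ has a continuous branch on $\overline{\HH_\mp}$, which lies in $W^{1,2}$ on bounded subsets.
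\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pde}]
Write $q'=q/(q-1)$. Suppose first that $q'<p_K$, and choose $p\in(q',p_K)$. Then $K<e^{2\pi}$, so $F$ is locally absolutely continuous. Integrating by parts in Lemma \ref{lem:poisson}, we get
\[
u_\varphi(x,t)=\frac1{2\pi i}\int_\R\frac{(w_+-w_-)\,F'(y)}{(F(y)-w_+)(F(y)-w_-)}\,\varphi(y)\,dy.
\]
For $k\ge0$ put $I_k=[x-2^kt,x+2^kt]$ and $d_k=d_a(I_k)$, and let $I_{-1}=\emptyset$. By quasisymmetry, $|w_+-w_-|\approx d_0$, and $|F(y)-w_\pm|\approx d_k$ for $y\in I_k\setminus I_{k-1}$. Also $d_0/d_k\lesssim2^{-\varepsilon k}$ for some $\varepsilon=\varepsilon(K)>0$. H\"older's inequality and \eqref{eq:RH} now give
\[
|u_\varphi(x,t)|\lesssim\sum_{k\ge0}\frac{d_0}{d_k^2}\int_{I_k}|\varphi||F'|\,dy\lesssim\sum_{k\ge0}2^{-\varepsilon k}\ave{|\varphi|^{p'}}_{I_k}^{1/p'}.
\]
Thus $N_*u_\varphi\lesssim(\mathcal M|\varphi|^{p'})^{1/p'}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Since $p'<q$, the estimate $(D_q)$ follows.

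Suppose next that $q'\ge p_K$. By \eqref{eq:generic} there is $a\in\cP_K$ with $M_{q'}(a)=\infty$. If $(D_q)$ held for this $a$, we would have $|u_\varphi(0,1)|\le C\|\varphi\|_{L^q}$. By Lemma \ref{lem:poisson} and duality, the function
\[
\log\frac{F-\Phi(i)}{F-\Phi(-i)}
\]
would have a distributional derivative in $L^{q'}(\R)$. Then $F\in W^{1,q'}_{\mathrm{loc}}(\R)$. So $\Gamma_a$ would be rectifiable, and $f'$ would be an $H^1$ function with boundary values in $L^{q'}$. This gives $f'\in H^{q'}$, which contradicts the choice of $a$.
\end{proof}

\end{document}
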